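# The classification of unoriented 3-2-1 topological quantum field theories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify once-extended unoriented three-dimensional TQFTs. They correspond bijectively to finite direct sums of modular tensor categories with an anomaly-free braid-reversing involution. In particular, we construct Reshetikhin–Turaev theory on non-orientable manifolds and show that every unoriented theory arises this way. We also exhibit infinitely many unoriented theories that are not of Turaev–Viro type.

## 1. Introduction

An *unoriented 3-2-1 theory* is a symmetric monoidal pseudofunctor
$$Z:\mathsf{Cob}_{\langle 3,2,1\rangle}\to 2\mathsf{Vect}_{\mathbb C}.$$
The source is the bicategory of unoriented closed 1-manifolds, surfaces and 3-manifolds with corners. The target is the bicategory of finite semisimple $\mathbb C$-linear categories. Young [Yo] constructed such theories from finite groups and pointed out that, unlike oriented theories, they had no classification. This paper gives one.

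### Previous results

* Oriented 3-2-1 theories are classified by finite direct sums of modular categories whose two Gauss sums agree. This is due to Bartlett, Douglas, Schommer-Pries and Vicary [BDSV]. Lim [Li] removed the dependence of the proof on a presentation of the bordism bicategory.
* Besides Young's Dijkgraaf–Witten theories, unoriented state sums were proposed in [BBCJW, Bh]. In these constructions the category of the circle is a Drinfeld centre.
* Wang and Levin [WL] and Barkeshli, Bonderson, Cheng, Jian and Walker [BBCJW] proposed two anomaly indicators for a unitary modular category with reflection symmetry. The latter authors predicted a three-dimensional theory when both are trivial, and a formula for its state spaces on $\mathbb{RP}^2$.
* For pseudo-unitary categories, Orii and Tachikawa [OT] proved that this formula gives non-negative integers, and related it to the indicators. They note that the TQFT has not been constructed in general. They announce work of Orii and Suzuki on invariants of non-orientable 3-manifolds.

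### Results

A **reflection** of a ribbon category $\mathcal C$ is a linear monoidal functor $T:\mathcal C\to\mathcal C$ with a monoidal isomorphism $\gamma:T^2\Rightarrow\mathrm{id}$ such that
$$T\gamma=\gamma T,\qquad T(c_{X,Y})=c_{TY,TX}^{-1},\qquad T(\theta_X)=\theta_{TX}^{-1}.$$
It is in particular an action of $\mathbb Z/2$, and it preserves the pivotal structure. Two pairs $(\mathcal C,T)$ are *equivalent* if there is a $\mathbb Z/2$-equivariant ribbon equivalence between them.

Let $\mathcal C$ be modular, with simple objects $a$, dimensions $d_a$, twists $\theta_a$ and unnormalized $S$-matrix $S_{ab}$. Put $\dim\mathcal C=\sum d_a^2$ and $p_\pm=\sum d_a^2\theta_a^{\pm1}$. A reflection forces $p_+=p_-$, and we then write $p$ for this number.

Applying $T$ and then the pivotal rotation gives an involution
$$\mathrm{Hom}(1,a\otimes Ta)\to\mathrm{Hom}(1,Ta\otimes a)\to\mathrm{Hom}(1,a\otimes Ta).$$
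Its trace $\nu_a$ is $\pm1$ if $Ta\cong a^*$, and $0$ otherwise. We have $\nu_{a^*}=\nu_a$, and $\theta_a=\pm1$ whenever $\nu_a\ne0$. Put
$$\eta_a=\theta_a\nu_a,\qquad q=\sum_a\nu_ad_a,\qquad m_a=\sum_xS_{ax}\eta_x .$$

**Definition.** The pair $(\mathcal C,T)$ is **anomaly-free** if $q=p$ and $m_a/p\ge0$ for all $a$. A finite direct sum of modular categories with a reflection is anomaly-free if each $T$-stable summand is anomaly-free and each other summand has $p_+=p_-$.

**Theorem A.** *Sending $Z$ to the category $Z(S^1)$, with the action of the reflection of $S^1$, is a bijection between*

* *equivalence classes of unoriented 3-2-1 theories, and*
* *equivalence classes of anomaly-free pairs $(\mathcal C,T)$, where $\mathcal C$ is a finite direct sum of modular categories.*

No unitarity is assumed. The next theorem shows that the anomaly consists of exactly two signs.

**Theorem B.** *For every modular category with a reflection there is a unique square root $\mathcal D$ of $\dim\mathcal C$ such that all $m_a/\mathcal D$ are non-negative integers. Moreover $p/\mathcal D=\pm1$ and $q/\mathcal D=\pm1$. The pair is anomaly-free exactly when both signs are $+1$. If all $d_a>0$, then $\mathcal D>0$.*

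For $d_a>0$, Theorem B is essentially contained in [OT], and the two signs are the indicators of [WL, BBCJW]. Theorem A proves that they are the complete obstruction, and that the theory is unique when it exists.

**Theorem C.** *For every prime $\ell\equiv1\pmod4$ there is an unoriented 3-2-1 theory whose circle category is modular, has positive dimensions, and is not a Drinfeld centre. The Witt classes of these categories are linearly independent over $\mathbb F_2$.*

### Method

Section 3 converts an extended theory into an ordinary TQFT with embedded graphs. Section 4 computes the obstruction, following Walker's view of Reshetikhin–Turaev theory as the boundary of a four-dimensional skein theory [Wa]; see [CGHP] for the oriented handle maps. Section 5 uses the universal construction of [BHMV]. That construction cannot produce a state space for $\mathbb{RP}^2$, which bounds no 3-manifold. We show that the universal symmetric tensor category is $\mathrm{Rep}(\mathbb Z/2)$, and recover the missing spaces from its fibre functor.

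We use the standard graphical calculus [Tu, BK], Cerf's theorem as stated in Section 4, and the classical bordism groups: $\Omega_2^O=\mathbb Z/2$ is detected by the Euler characteristic, $\Omega_3^O=0$, and $\Omega_4^O$ is generated by $\mathbb{RP}^4$ and $\mathbb{CP}^2$.

## 2. Graphs in unoriented 3-manifolds

Manifolds are smooth and compact, and are unoriented unless stated otherwise.

**Tangles.** Let $\Lambda$ be a finite set of colours. A *marked surface* is a closed surface with finitely many disjoint parametrized discs, each with a sign and a colour. A *strand* in a 3-manifold is a coloured embedding of $D^2\times L$, where $L$ is a directed arc or circle.

A *tangle bordism* is a bordism of marked surfaces containing disjoint strands whose ends are exactly the marked discs. Strands point upward at positive discs and downward at negative discs. Up to diffeomorphism relative to the boundary, tangle bordisms form a rigid symmetric monoidal category. The dual $\Sigma^*$ is $\Sigma$ with its signs reversed.

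**Strict models.** Let $\mathcal C$ be a finite semisimple ribbon category with a reflection, and let $\Lambda$ represent its simple objects. The unit need not be simple. A *letter* $(a,\varepsilon,r)\in\Lambda\times\{\pm\}\times\{0,1\}$ stands for $T^ra$ if $\varepsilon=+$, and for its dual if $\varepsilon=-$. A word stands for the tensor product of its letters.

We work in the category whose objects are words and whose morphisms are those of $\mathcal C$. There $T$ changes $r$ in every letter, and is a strict monoidal involution preserving evaluations and coevaluations. Adding direct sums and splitting idempotents recovers $\mathcal C$. Two pairs are equivalent exactly when these strict models are isomorphic over a bijection of the colours.

**Graphs.** A word determines a row of marked discs along the $x$-axis of a square. Up to scaling and translation, the disc of $(a,\varepsilon,r)$ is parametrized by $(u,v)\mapsto(\varepsilon u,(-1)^rv)$. Thus $y\mapsto-y$ changes $w$ into $Tw$.

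A *coupon* is an embedded cube, with strands attached according to words $w$ at the bottom and $w'$ at the top, and with a label $f\in\mathrm{Hom}(w,w')$. We identify it with the same cube, reparametrized by $y\mapsto -y$ and labelled $Tf$. A *graph* consists of strands and coupons.

In an oriented region, parametrize all coupons positively. Read a strand of colour $a$ as the band $[-1,1]\times L$, coloured $a$ if $D^2\times L$ is positively embedded and $Ta$ otherwise. This gives an ordinary ribbon graph. So a graph $\Gamma$ in a cube has a Reshetikhin–Turaev value $F(\Gamma)$. The axioms of a reflection say that its mirror image under $y\mapsto-y$ has value $TF(\Gamma)$. Hence the relations $\ker F$ do not depend on the orientation of the cube.

For a 3-manifold $M$ with marked boundary, the *skein module* $\mathrm{Sk}(M)$ is the span of the isotopy classes of graphs, modulo these relations in all embedded cubes. The skein module of a cube is $\mathrm{Hom}(w,w')$. We write $\mathbb S(w,w')$ for the boundary of that cube, viewed as an outgoing marked sphere.

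**Handles.** Suppose that $k$ negative discs of $\Sigma_1$ are paired with $k$ positive discs of $\Sigma_2$, with common colours $\mathbf a=(a_1,\dots,a_k)$. Attach a 1-handle to the cylinder along each pair and join the strands through it. This gives a tangle bordism
$$H_{\mathbf a}:\Sigma_1\sqcup\Sigma_2\to\Sigma_1\#\Sigma_2,$$
whose target does not depend on $\mathbf a$.

**Definition.** A **graph theory** for $(\mathcal C,T)$ is a symmetric monoidal functor $V$, from marked surfaces and bordisms with graphs to vector spaces, which satisfies the skein relations and the following axioms.

* **(G1)** The map $\mathrm{Hom}(w,w')\to V(\mathbb S(w,w'))$, given by a cube with one coupon, is bijective.
* **(G2)** The maps $V(H_{\mathbf a})$ give a bijection $\bigoplus_{\mathbf a}V(\Sigma_1)\otimes V(\Sigma_2)\to V(\Sigma_1\#\Sigma_2)$.

## 3. Extended theories are graph theories

**Proposition 3.1.** *Equivalence classes of unoriented 3-2-1 theories correspond bijectively to isomorphism classes of triples $(\mathcal C,T,V)$. Here $\mathcal C$ is a finite semisimple ribbon category in its strict model, $T$ is a reflection, and $V$ is a graph theory.*

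*Proof.* **Step 1: unpacking $Z$.** Every closed 1-manifold is a union of circles. The free symmetric monoidal bicategory on one object is the groupoid of finite sets [GO]. So we may assume that $Z(I\times S^1)=Z(S^1)^{\boxtimes I}$ for finite sets $I$, with bijections acting by permutations. We normalize equivalences of theories in the same way.

Let $\Lambda$ represent the simple objects of $Z(S^1)$. Removing the discs from a marked surface $\Sigma$ leaves a bordism $\Sigma^\circ$ from the positive circles, with colours $a_i$, to the negative circles, with colours $b_j$. Put
$$V(\Sigma)=\mathrm{Hom}\big(\boxtimes_jb_j,\;Z(\Sigma^\circ)(\boxtimes_ia_i)\big).$$
These spaces are the matrix entries of the functor $Z(\Sigma^\circ)$.

Call a tangle bordism *straight* if every strand has one end on the source and one on the target. Removing the strands turns straight bordisms into the 2-morphisms of $\mathsf{Cob}_{\langle3,2,1\rangle}$. Hence $Z$ amounts to the following data.

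* **(E1)** A symmetric monoidal functor $V$ on straight bordisms.
* **(E2)** A basis vector $u_a$ of $V(A_a)$, where $A_{ab}$ is the capped identity cylinder and $A_a=A_{aa}$. For $a\ne b$ we have $V(A_{ab})=0$.
* **(E3)** Gluing maps $g_{\mathbf a}:V(\Sigma_1)\otimes V(\Sigma_2)\to V(\Sigma_1\#\Sigma_2)$ whose sum over $\mathbf a$ is bijective. They are natural for straight bordisms, associative, compatible with disjoint union, and have the $u_a$ as units.

Indeed, $g$ and $u$ are the compositor and unitor of $Z$. The compositor glues all circles at once; to glue only some, add identity cylinders carrying the vectors $u_a$. After our normalization, the modifications in the definition of a symmetric monoidal pseudofunctor are identities, and their axioms say that $V$ is symmetric monoidal.

Conversely, such data form a symmetric monoidal double functor and so define a theory [HS]. Two theories are equivalent exactly when their data are isomorphic.

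**Step 2: bending strands.** We extend $V$ to all tangle bordisms, in such a way that $V(H_{\mathbf a})=g_{\mathbf a}$.

The identity bordism of two points is joined to the transposition by a saddle, which is an eight-sided disc. Let $s$ be its product with $S^1$. Then $Z(s)$ is a natural transformation $X\boxtimes Y\to Y\boxtimes X$. On $a\boxtimes b$ it is zero if $a\neq b$, and a scalar $\lambda_a$ if $a=b$.

We claim that $\lambda_a\ne0$. Join the second outgoing point to the second incoming point by an arc. The saddle becomes a rectangle with a hole, and filling the hole gives the identity of an interval. Multiplying by $S^1$ shows that the identity transformation of $\mathrm{id}_{Z(S^1)}$ factors through the partial trace of $Z(s)$. At $a$, this partial trace is built from the components of $Z(s)$ at the objects $a\boxtimes Y$. They would all vanish if $\lambda_a=0$, which proves the claim.

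Define $t_a:V(A_a)\to\mathbb C$ by $t_a(u_a)=\lambda_a^{-1}$.

Remove from $H_{\mathbf a}$ a small ball on each joined strand, and regard the new boundary spheres as outgoing. The result $H^\circ$ is straight. It can also be built as follows: glue an identity cylinder to each paired disc, apply $s$ to each pair of cylinders, and apply the identity to $\Sigma_1$ and $\Sigma_2$. Naturality and unitality in (E3) therefore give
$$V(H^\circ)(v_1\otimes v_2)=g_{\mathbf a}(v_1\otimes v_2)\otimes\bigotimes_i\lambda_{a_i}u_{a_i}.\tag{1}$$

Now let $M$ be any tangle bordism. Choose points on its strands and call them sources and sinks, so that the two kinds alternate along each strand. Ends on the incoming boundary count as sources, and ends on the outgoing boundary count as sinks. Each closed strand must receive at least one pair.

Remove a small ball about each chosen point. Regard its boundary $A_a$ as incoming for a source and outgoing for a sink. This gives a straight bordism $M^\circ$. Define $V(M)$ from $V(M^\circ)$ by inserting $u_a$ at the sources and applying $t_a$ at the sinks.

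Two choices differ by isotopy and by inserting or deleting adjacent source–sink pairs. Such a pair can be slid along its strand into the incoming collar. Inserting it then amounts to precomposing with the bordism $H^\circ$ that glues on one copy of $A_a$. By (1), the effect is $v\mapsto g(v\otimes u_a)=v$. So $V(M)$ is well defined.

Choices on two bordisms give a choice on their composite and on their union. Hence $V$ is a symmetric monoidal functor. By (1), $V(H_{\mathbf a})=g_{\mathbf a}$. By construction, $u_a$ is the value of a ball with one unknotted, untwisted strand.

**Step 3: the ribbon category.** For words $w,w'$, define
$$\mathrm{Hom}(w,w')=V(\mathbb S(w,w')).$$
Evaluate a graph with coupons labelled by these spaces as follows. Remove the coupons, regard their boundaries as incoming spheres, apply $V$, and insert the labels. By functoriality, a subgraph in a cube can be replaced by one coupon labelled with its value.

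Define composition and tensor product by the two standard graphs with two coupons. Define identities, braidings, twists, evaluations and coevaluations by the standard tangles. Each axiom of a strict ribbon category equates two isotopic graphs, so it holds.

On graphs in a cube, $V$ and $F$ are monoidal functors that agree on generators. Hence they are equal, and $V$ satisfies the skein relations.

Let $T$ be the action of the diffeomorphism $\mathbb S(w,w')\to\mathbb S(Tw,Tw')$ given by $y\mapsto-y$. Diffeomorphism invariance shows that mirroring a graph applies $T$ to its value. So $T$ is a strict monoidal involution that inverts braidings and twists. The identification of mirrored coupons holds by definition.

Axiom (G1) is a tautology, and (G2) is (E3). By (E2), $\mathrm{Hom}(a,b)$ has dimension $\delta_{ab}$. The composition map
$$\bigoplus_a\mathrm{Hom}(a,w')\otimes\mathrm{Hom}(w,a)\to\mathrm{Hom}(w,w')$$
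is given by the bordisms $H_a$, so it is bijective. Thus every word is a retract of a finite sum of colours. The completed category $\mathcal C$ is therefore semisimple, with simple objects $\Lambda$.

**Step 4: the inverse construction.** Given a graph theory $V$, restrict it to straight bordisms. Let $u_a$ be the value of the ball with one strand, and put $g_{\mathbf a}=V(H_{\mathbf a})$. Then (G1) gives (E2), and (G2) gives the bijectivity in (E3).

The other conditions in (E3) are equalities of tangle bordisms. Associativity and compatibility with unions hold because disjoint handles commute. Unitality holds because a ball cancels a 1-handle attached to it. For naturality, both composites are obtained from the complements of the paired strands by gluing in the same piece: the part of $H_{\mathbf a}$ lying over a neighbourhood of the paired discs.

Starting from (E1)–(E3), Step 2 shows that we recover the same data.

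Starting from a graph theory, let $t_a'$ be the value of the ball that fills a sink. Removing and refilling a source–sink pair changes nothing, so (1) gives $\lambda_at_a'(u_a)=1$. Hence $t_a'=t_a$, and Step 2 recovers $V$ on tangles. By (G1), Step 3 recovers $\mathcal C$, $T$ and the values on graphs. ∎

The category $\mathcal C$ is $Z(S^1)$ with its usual structure. For the pair of pants $P$ we have
$$\mathrm{Hom}(c,Z(P)(a\boxtimes b))=V(\mathbb S(c,ab))=\mathrm{Hom}(c,a\otimes b).$$
The braiding and twist come from the half twist and the Dehn twist, and $T$ comes from the reflection of $S^1$.

## 4. Surgery and the anomaly

In this section $\mathcal C$ is modular, $T$ is a reflection, and $\mathcal D$ is either square root of $\dim\mathcal C$.

Let $\omega=\sum_ad_a\,a$. An $\omega$-coloured closed strand is unchanged by reversing its direction or reflecting $D^2$, because duality and $T$ permute the simple objects and preserve dimensions. We use three standard identities [BK, §3.1]. Each takes place in an orientable region.

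* **Sliding.** Any strand can slide over an $\omega$-coloured circle.
* **Killing.** A 0-framed $\omega$-coloured meridian around a word $w$ equals $\mathcal D^2\pi_w$. Here $\pi_w$ projects onto the largest summand of $w$ that is a multiple of $1$.
* **Spheres.** If a graph crosses an embedded sphere in $w$, then inserting $\pi_w$ there does not change its class. To see this, pull a small $\omega$-coloured unknot around the back of the sphere and apply killing.

Let $M'$ be obtained from $M$ by surgery on an embedded $S^{k-1}\times D^{4-k}$ in its interior. This is the effect of a four-dimensional $k$-handle. Define $\Phi_k:\mathrm{Sk}(M)\to\mathrm{Sk}(M')$ as follows.

| $k$ | Operation on a graph | Factor |
|---|---|---|
| 0 | Add an empty $S^3$. | $\mathcal D$ |
| 1 | Move the graph off the two balls. | $\mathcal D^{-1}$ |
| 2 | Move the graph off the solid torus, and add the framed belt circle coloured $\omega$. | $\mathcal D^{-1}$ |
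| 3 | Cut the graph along the sphere, and fill the two new balls with $\sum_if_i\otimes f^i$. | $\mathcal D$ |
| 4 | Evaluate the graph in the deleted $S^3$. | $\mathcal D^{-1}$ |

For $k=3$, the $f_i$ and $f^i$ are dual bases of the skein modules of the two balls. The pairing glues the balls and evaluates in $S^3$. Evaluation in $S^3$ needs no orientation, because $T$ is the identity on $\mathrm{End}(1)=\mathbb C$.

**Lemma 4.1.**

1. *The maps $\Phi_k$ are well defined and natural under diffeomorphisms. They are unchanged by orthogonal reparametrization of the handle, and commute when the attaching regions are disjoint.*
2. *A cancelling pair of handles induces the identity.*
3. *The dual surgery induces the inverse of $\Phi_k$.*

*Proof.* (1) A cube supporting a skein relation can be shrunk away from the attaching sphere. So it suffices to consider isotopies of the graph.

For $k=1$, a generic isotopy misses the two attaching points. For $k=2$, passing a strand through the attaching circle changes the result by a slide over the belt circle. For $k=3$, an isotopy moves pieces of graph in $S^2\times I$ from one side of the cut to the other. Such a piece acts on the skein modules of the two balls by mutually transpose maps, so the result is unchanged. The other assertions follow directly from the definitions.

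(2) The attaching regions meet the original manifold inside a ball, and we move the graph out of that ball. For indices $(0,1)$ and $(3,4)$, the factors cancel. For $(1,2)$, the belt circle is a 0-framed unknot, and we get $\mathcal D^{-2}\dim\mathcal C=1$. For $(2,3)$, the belt circle meets the attaching sphere once. Only the colour $1$ survives, and the factors cancel.

(3) This is clear for $k=0,1,4$. For $k=3$, the composite inserts $\sum_i f_if^i=\pi_w$, so the sphere identity applies. For $k=2$, the composite adds the attaching circle and a 0-framed meridian of it, both coloured $\omega$, with the factor $\mathcal D^{-2}$. Killing removes them. ∎

Cerf's theorem says that any two handle decompositions of a bordism are related by isotopies, reorderings of disjointly attached handles, and creations or cancellations of pairs [Ce], [GS, Theorem 4.2.12]. It does not require orientability. Consequently, maps with properties (1) and (2) compose to an invariant of the bordism. See [Ju, Theorem 1.8] for this formulation, written there for oriented manifolds, and [Wa] for skein theories with general tangential structure.

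Thus a four-dimensional bordism $W:M\to M'$ between closed 3-manifolds gives a map
$$\alpha(W):\mathrm{Sk}(M)\to\mathrm{Sk}(M'),$$
compatible with composition and disjoint union. By (3), $\alpha(\overline W)=\alpha(W)^{-1}$, where $\overline W$ is $W$ read backwards.

**Lemma 4.2.** *On closed 4-manifolds, $\alpha$ defines a homomorphism $\Omega_4^O\to\{\pm1\}$.*

*Proof.* If $W$ is closed then $\overline W=W$, so $\alpha(W)^2=1$. Also $\alpha(S^4)=1$.

View $X=S^j\times D^{4-j}$ and $Y=D^{j+1}\times S^{3-j}$ as bordisms from $\varnothing$ to their common boundary. Then $\alpha(Y)^{-1}\alpha(X)=\alpha(S^4)=1$. So $\alpha$ is invariant under surgery on 4-manifolds, and hence under bordism. ∎

We now derive the two formulas predicted in [BBCJW]. Let
$$N=(S^2\times S^1)/\{\pm1\}$$
be the mapping torus of the antipodal map of $S^2$. Let $\mathrm{tr}_N=\Phi_4\Phi_3:\mathrm{Sk}(N)\to\mathbb C$ be given by surgery on a spherical fibre. Let $K$ be a fibre of the circle bundle $N\to\mathbb{RP}^2$, framed by neighbouring fibres. Write $K_x$ for $K$ with colour $x$.

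**Lemma 4.3.**

1. $\mathrm{tr}_N(K_x)=\nu_x$.
2. *$\alpha(\mathbb{CP}^2)=p/\mathcal D$ and $\alpha(\mathbb{RP}^4)=q/\mathcal D$.*
3. *Let $\Gamma_a\subset\mathbb{RP}^2\times S^1$ be the product of $S^1$ with a marked disc of colour $a$. There is a surgery from $\mathbb{RP}^2\times S^1$ to $N$ with $\mathrm{tr}_N\Phi_2(\Gamma_a)=m_a/\mathcal D$.*

*Proof.* (1) The circle $K$ meets a spherical fibre in two antipodal points, with antipodal framings. So $\mathrm{tr}_N(K_x)$ is the trace of $-\mathrm{id}$ on the skein module $\mathrm{Hom}(1,x\otimes Tx)$ of the ball.

Represent a vector by a flat coupon with two opposite legs. The map $-\mathrm{id}$ is reflection in the plane of the coupon, followed by a half turn in that plane. These act by $T$ and by the pivotal rotation. The trace is therefore $\nu_x$.

(2) The manifold $\mathbb{CP}^2$ has handles of indices $0,2,4$. The belt circle is a $\pm1$-framed unknot, on which $\omega$ has value $p$. This gives $p/\mathcal D$.

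Next, write
$$\mathbb{RP}^4=(S^2\times D^2)/\{\pm1\}\;\cup_N\;(D^3\times S^1)/\{\pm1\}.$$
The first piece is a disc bundle over $\mathbb{RP}^2$. The cells of the base give it handles of indices $0,1,2$, and the framed belt circle of the 2-handle is $K$. The second piece consists of the handles defining $\mathrm{tr}_N$. Hence $\alpha(\mathbb{RP}^4)=\mathcal D^{-1}\sum_xd_x\nu_x$.

(3) Perform surgery on a circle $\{\mathrm{pt}\}\times S^1$ disjoint from $\Gamma_a$, with the product framing. Its complement is a Möbius band times $S^1$. This is the mapping torus of $(z,t)\mapsto(z,-t)$ on $S^1\times[-1,1]$.

The surgery caps off each annular fibre. The result is the mapping torus $N'$ of the reflection of $S^2$ in its equator. The belt circle $K'$ is the trajectory of the poles, framed by a constant horizontal vector. The strand $\Gamma_a$ becomes a 0-framed meridian of $K'$, so it multiplies $K'_x$ by $S_{ax}/d_x$.

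Rotate the fibre at time $t\in[0,1]$ through the angle $\pi t$ about the polar axis. This identifies $(N,K)$ with $(N',K')$. Since $K$ passes through each fibre twice, the two framings differ by one full twist. Hence $\mathrm{tr}_N(K'_x)=\theta_x^{\pm1}\nu_x=\eta_x$, and
$$\mathrm{tr}_N\Phi_2(\Gamma_a)=\mathcal D^{-1}\sum_xd_x\frac{S_{ax}}{d_x}\eta_x=\frac{m_a}{\mathcal D}.$$
The directions of the circles do not matter, since $\eta_{x^*}=\eta_x$. ∎

## 5. Existence and uniqueness of graph theories

In this section $\mathcal C$ is a ribbon fusion category, so its unit is simple, and $T$ is a reflection.

**Proposition 5.1.** *Suppose that a graph theory $V$ exists. Then $\mathcal C$ is modular, $(\mathcal C,T)$ is anomaly-free, and $V(S^3)=1/p$. Moreover $V$ is invariant under all the maps $\Phi_k$, formed with $\mathcal D=p$.*

*Proof.* By (G1), the empty ball spans the line $V(S^2)$. The duality pairing on this line is nondegenerate, so $V(S^3)\ne0$. Put $\mathcal D=V(S^3)^{-1}$.

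Build a torus $\mathbb T$ from two spheres with two discs each. By (G1) and (G2), $V(\mathbb T)$ is spanned by the vectors $e_a$ given by $D^2\times S^1$ with its core coloured $a$. Gluing two such solid tori into $S^2\times S^1$, with oppositely directed cores, gives $\dim V(A_{ab})=\delta_{ab}$. So the $e_a$ form a basis.

The same holds for the complementary solid torus in $S^3$. The matrix of the duality pairing between these two bases is $\mathcal D^{-1}S$. Hence $S$ is invertible and $\mathcal C$ is modular.

Next we have
$$V(S^2\times I)=\mathcal D\,V(D^3\sqcup D^3),\qquad V(S^1\times D^2)=\mathcal D^{-1}\sum_ad_ae_a.\tag{2}$$
The first identity lies in the line $V(S^2\sqcup S^2)$, and is checked by pairing with two balls. In the second, the coefficient of $e_a$ is the value of an unknot in $S^3$.

Pairing the second identity with $S^1\times D^2$ gives $1=\mathcal D^{-2}\dim\mathcal C$. Now (2) and $V(S^3)=\mathcal D^{-1}$ say that $V$ is invariant under $\Phi_0,\Phi_1,\Phi_2$. It is then invariant under their inverses too.

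It follows that $\alpha(W)=1$ for every closed $W$. Lemma 4.3 gives $p=q=\mathcal D$ and
$$m_a/p=V(\mathbb{RP}^2\times S^1,\Gamma_a)=\dim V(\mathbb{RP}^2,a)\ge0.\qquad∎$$

### The universal category

Assume now that $\mathcal C$ is modular and $p=q$. Take $\mathcal D=p$, which is allowed because $p^2=p_+p_-=\dim\mathcal C$. By Lemmas 4.2 and 4.3, $\alpha=1$ on all closed 4-manifolds.

Every closed 3-manifold $M$ admits a bordism $W:M\to\varnothing$. Put
$$\tau(M,\Gamma)=\alpha(W)(\Gamma).$$
This does not depend on $W$, because $\alpha(W')\alpha(W)^{-1}$ is the value of a closed 4-manifold. The invariant $\tau$ is multiplicative, satisfies the skein relations, and is invariant under all $\Phi_k$.

Take linear combinations of bordisms with graphs. Call $f:\Sigma\to\Sigma'$ *negligible* if $\tau$ vanishes on the closure of $hf$ for every $h:\Sigma'\to\Sigma$. The negligible morphisms form a tensor ideal. Let $\mathcal K$ be the quotient, completed under direct sums and splitting of idempotents.

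Then $\mathcal K$ is a rigid symmetric monoidal category with $\mathrm{End}(\varnothing)=\mathbb C$, and its traces are computed by $\tau$. The skein relations and the relations $\Gamma=\Phi_k\Gamma$ hold in $\mathcal K$.

Since $\Omega_3^O=0$, two 3-manifolds with the same boundary are related by interior surgeries. This gives:

> **(∗)** For any one bordism $M:\Sigma\to\Sigma'$, the graphs in $M$ span $\mathrm{Hom}_{\mathcal K}(\Sigma,\Sigma')$.

**Proposition 5.2.** *Exactly one of the following holds.*

* *$\mathcal K\simeq\mathrm{Rep}(\mathbb Z/2)$, and all $m_a/p$ are non-negative integers.*
* *$\mathcal K$ is equivalent to super vector spaces, and all $m_a/p$ are non-positive integers.*

*The $m_a$ are not all zero.*

*Proof.* Call a marked surface even or odd according to its Euler characteristic. Even surfaces bound, and there are no bordisms between surfaces of different parity.

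For even $\Sigma$, put $U(\Sigma)=\mathrm{Hom}_{\mathcal K}(\varnothing,\Sigma)$. By construction it pairs nondegenerately with $U(\Sigma^*)$. So for even $\Sigma,\Sigma'$ the map
$$U(\Sigma)\otimes U(\Sigma')\to U(\Sigma\sqcup\Sigma')\tag{3}$$
is injective. It is surjective by (∗), applied to a disjoint union of bounding manifolds.

Thus $U$ is a monoidal functor on a rigid category. Its values are therefore finite-dimensional, and
$$\mathrm{Hom}_{\mathcal K}(\Sigma,\Sigma')=U(\Sigma^*\sqcup\Sigma')=\mathrm{Hom}(U\Sigma,U\Sigma').$$
Hence the even part of $\mathcal K$ is the category of finite-dimensional vector spaces.

Let $P_a$ be $\mathbb{RP}^2$ with one disc of colour $a$. By Lemma 4.3, its categorical dimension is $m_a/p$. Since $S$ is invertible and $\eta_1=1$, some $m_a$ is nonzero. Fix such an $a$ and put $E=\mathrm{End}(P_a)\ne0$.

Apply (3) to two copies of the even surface $P_a^*\sqcup P_a$. This gives an algebra isomorphism
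$$E\otimes E\cong\mathrm{End}(P_a\sqcup P_a).$$
The right side is a matrix algebra, since $P_a\sqcup P_a$ is even. Therefore $E$ is finite-dimensional and simple, so it is a matrix algebra.

Let $L$ be the image of a primitive idempotent of $E$. Then $\mathrm{End}(L)=\mathrm{End}(L\otimes L)=\mathbb C$. As $L\otimes L$ is even, $L\otimes L\cong1$. Every odd object $X\cong L\otimes(L\otimes X)$ is thus a sum of copies of $L$.

So $\mathcal K$ is a symmetric fusion category with simple objects $1$ and $L$, where $L\otimes L\cong1$. It is $\mathrm{Rep}(\mathbb Z/2)$ if $\dim L=1$, and super vector spaces if $\dim L=-1$. Finally, for every $b$, the number $m_b/p$ is $\dim L$ times the multiplicity of $L$ in $P_b$. ∎

**Theorem 5.3.** *A ribbon fusion category with a reflection has a graph theory if and only if it is modular and anomaly-free. The graph theory is then unique up to isomorphism.*

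*Proof.* Necessity is Proposition 5.1.

**Existence.** In the anomaly-free case, $\mathcal K\simeq\mathrm{Rep}(\mathbb Z/2)$. Let $V$ be the quotient functor to $\mathcal K$, followed by the forgetful functor. On even surfaces $V=U$.

By (∗), $\mathrm{Hom}(w,w')$ maps onto $U(\mathbb S(w,w'))$. The map is injective because the trace pairing of $\mathcal C$ is nondegenerate. This proves (G1).

For (G2), we attach the handles one at a time. Let $H_a:\Sigma_a\to\Sigma^\#$ join one pair of discs of colour $a$, which may lie on the same component. Let $\overline H_a:\Sigma^\#\to\Sigma_a$ be the reversed bordism, with its strands directed according to the signs.

The composite $\overline H_bH_a$ contains a sphere crossed once by the $a$-strand and once by the $b$-strand. Surgery on this sphere gives the cylinder. The skein module of each new ball is zero if $a\ne b$. If $a=b$ it is spanned by an arc, and the two arcs pair to $d_a$. Invariance under $\Phi_3$ gives
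$$\overline H_bH_a=\delta_{ab}\,\frac{\mathcal D}{d_a}\,\mathrm{id}.$$

The composite $H_a\overline H_a$ is the cylinder on $\Sigma^\#$, surgered along the meridian of the new tube. Its closed $a$-strand is the framed belt circle. Invariance under $\Phi_2$ gives
$$\sum_a\frac{d_a}{\mathcal D}\,H_a\overline H_a=\mathrm{id}.$$
Thus the $H_a$ give an isomorphism $\bigoplus_a\Sigma_a\cong\Sigma^\#$ in $\mathcal K$. This proves (G2).

**Uniqueness.** Let $V'$ be any graph theory. By Proposition 5.1 it is invariant under the maps $\Phi_k$, so it agrees with $\tau$ on closed manifolds.

Let $\Sigma=\partial M$ be an even marked surface. The cylinder on $\Sigma$ is related by surgeries to $M\sqcup M$. Hence the identity of $V'(\Sigma)$ is a linear combination of composites
$$V'(\Sigma)\to\mathbb C\to V'(\Sigma)$$
given by graphs in $M$. It follows that $V'$ kills every negligible morphism $\varnothing\to\Sigma$. By duality it kills all negligible morphisms.

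So $V'$ comes from a symmetric fibre functor on $\mathcal K\simeq\mathrm{Rep}(\mathbb Z/2)$. Over $\mathbb C$, such a functor is unique up to monoidal isomorphism. ∎

**The oriented variant.** The same arguments apply to oriented manifolds, with no reflection. Then $\alpha$ is a homomorphism $\Omega_4^{SO}=\mathbb Z\to\mathbb C^\times$, with values $p_\pm/\mathcal D$ on the two orientations of $\mathbb{CP}^2$. Also $\Omega_3^{SO}=\Omega_2^{SO}=0$, so $\mathcal K$ has no odd part. Hence a ribbon fusion category has an oriented graph theory exactly when it is modular with $p_+=p_-$, and that theory is unique.

## 6. Proofs of Theorems A and B

### Proof of Theorem A

By Proposition 3.1, it suffices to show that a pair $(\mathcal C,T)$ has a graph theory exactly when it is an anomaly-free direct sum of modular categories, and that this theory is unique. We reduce to the case of a simple unit.

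Since $\mathcal C$ is braided, it is a direct sum of ribbon fusion categories $\mathcal C_i$, for $i$ in a finite set $J$. Let $\epsilon_i\in\mathrm{End}(1)$ be the corresponding idempotents. The reflection permutes $J$.

A *vacuum* on a 3-manifold is a locally constant function $\phi$ from its orientation double cover to $J$ that intertwines the deck transformation with $T$. A vacuum on a surface $\Sigma$ is one on $\Sigma\times I$. Given $\phi$, let $(M,\Gamma,\phi)$ be obtained by adding to each component a coupon without legs, labelled by the idempotent that $\phi$ assigns to its orientation. Then
$$(M,\Gamma)=\sum_\phi(M,\Gamma,\phi)\quad\text{in }\mathrm{Sk}(M).$$
Indeed, insert $\sum_i\epsilon_i$ in each component. On a non-orientable component, write $\epsilon_i=\epsilon_i^2$ and carry one factor around an orientation-reversing loop. This gives $\epsilon_i\epsilon_{Ti}$, which vanishes unless $Ti=i$.

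Cylinders with vacua are orthogonal idempotents. Therefore every graph theory decomposes as
$$V(\Sigma)=\bigoplus_\phi V(\Sigma,\phi),\qquad V(M,\Gamma)=\sum_\phi V(M,\Gamma,\phi).\tag{4}$$
A term vanishes unless all colours lie in the summands prescribed by $\phi$.

On a connected manifold, a vacuum takes values in one orbit of $T$. For a fixed point $i$, it contains no further information. For a free orbit $\{i,Ti\}$, it is the same as an orientation, namely the one on which it takes the value $i$.

So $V$ yields a graph theory for each $T$-stable summand, and an oriented graph theory for one summand from each exchanged pair. Conversely, (4) assembles any such family into a symmetric monoidal functor, because a vacuum on a composite bordism is a compatible pair of vacua on its pieces.

These constructions are mutually inverse. The maps in (G1) and (G2) split over the vacua on their target surfaces, so the axioms hold for $V$ exactly when they hold for each member of the family. Theorem 5.3 and its oriented variant complete the proof. ∎

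### Proof of Theorem B

Let $\mathcal D$ be either square root of $\dim\mathcal C$. Lemmas 4.2 and 4.3 give $p,q\in\{\pm\mathcal D\}$.

The quantities $p$, $q$ and $m_a$ are multiplicative under Deligne products. So Proposition 5.2 applies to $\mathcal C\boxtimes\mathcal C$, and shows that $(m_a/\mathcal D)^2\in\mathbb Z$.

Next, let $\mathcal P$ be the category of $(\mathbb Z/2)^2$-graded vector spaces, with braiding
$$c(g,h)=(-1)^{g_1h_2}\quad\text{or}\quad c(g,h)=(-1)^{g_1h_2+g_1h_1+g_2h_2}.$$
These are the toric code and the three-fermion category. Let $T$ be the identity functor with tensor structure $c$, and let $\gamma$ be a character $\chi$.

Then $\nu_g=\chi(g)\theta_g$ and $\eta=\chi$. So one $m_g$ equals $4$ and the others vanish. For the two braidings, $p=2$ and $p=-2$ respectively. We have $q=p$ for trivial $\chi$, and $q=-p$ for $\chi(g)=(-1)^{g_1+g_2}$. Thus these examples realize all four values $(p,q)=(\pm2,\pm2)$.

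Choose $\mathcal P$ so that $\mathcal C\boxtimes\mathcal P$ has $p=q=2\mathcal D$. By Proposition 5.2, the numbers $2m_a/\mathcal D$ are integers of one sign. Since $(m_a/\mathcal D)^2\in\mathbb Z$, the numbers $m_a/\mathcal D$ are themselves integers. They are not all zero, so exactly one choice of $\mathcal D$ makes them non-negative.

For this choice, being anomaly-free means $p=q=\mathcal D$. Finally, $\sum_ad_aS_{ax}=\delta_{x,1}\dim\mathcal C$ gives
$$\mathcal D=\sum_ad_a\,\frac{m_a}{\mathcal D},$$
which is positive if all $d_a$ are. ∎

### Values of the theory

Let $(\mathcal C,T)$ be modular and anomaly-free. The proofs give
$$Z(S^3)=\frac1p,\qquad Z(\text{Möbius band})=\bigoplus_aa^{\oplus m_a/p},\qquad Z(N_L)=p^{-|L|}\,\mathrm{tr}_N(\omega_L).$$
Here $N_L$ is obtained by surgery on a framed link $L\subset N$ with $|L|$ components, and $\omega_L$ is $L$ coloured by $\omega$.

The positivity condition in the definition of anomaly-free cannot be dropped. The three-fermion category with trivial $\chi$ has $p=q=-2$. It defines an invariant $\tau$ of all closed unoriented 3-manifolds, but $\mathbb{RP}^2$ would have a state space of dimension $-2$.

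## 7. Proof of Theorem C

Fix a prime $\ell\equiv1\pmod 4$, and let $\mathcal B=\mathcal C(\mathfrak{so}_\ell,2)$ with positive dimensions. We use three known facts.

* $\mathcal B$ has exactly one nontrivial invertible object $b$. It generates a copy of $\mathrm{Rep}(\mathbb Z/2)$, and condensing it gives a pointed modular category with group $\mathbb Z/\ell$ [ACRW].
* $\mathcal B$ has a braid-reversing monoidal autoequivalence $T$ [EM]. This also follows from [ACRW], by which $\mathcal B$ is determined by the quadratic form on $\mathbb Z/\ell$ and the Frobenius–Schur indicator of a spinor. Reversing the braiding preserves both up to isomorphism, because $-1$ is a square modulo $\ell$.
* Every braided autoequivalence of $\mathcal B$ is isomorphic to the identity [EM, Theorem 1.1].

Choose a monoidal isomorphism $\gamma:T^2\Rightarrow\mathrm{id}$. It need not satisfy $T\gamma=\gamma T$. We remove this obstruction by adding a gauge theory and condensing, an idea from [BC].

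The ratio $T\gamma/\gamma T$ is a character of the universal grading group $\mathbb Z/2$ of $\mathcal B$. So it is the double braiding with $b^j$, for some $j\in\{0,1\}$.

Let $\mathcal Q$ be the category of $(\mathbb Z/4)^2$-graded vector spaces with braiding $\mathrm i^{g_1h_2}$. This is the Drinfeld centre of $\mathrm{Vec}_{\mathbb Z/4}$. The functor $T(g_1,g_2)=(g_1,-g_2)$, with tensor structure $\mathrm i^{-g_1h_2}$, reverses the braiding and squares strictly to the identity. On $\mathcal Q$, take
$$\gamma_g=\mathrm i^{\,kg_1+jg_2},$$
where $k$ will be chosen below. Then $T\gamma/\gamma T=(-1)^{jg_2}$, which is the $j$-th power of the double braiding with $(2,0)$.

Put $z=b\boxtimes(2,0)$, and let $\mathcal E$ be its centralizer in $\mathcal B\boxtimes\mathcal Q$. The total ratio $T\gamma/\gamma T$ is the double braiding with $z^j$, so it is trivial on $\mathcal E$. Since $Tz\cong z$, the pair $(T,\gamma)$ is a reflection of $\mathcal E$.

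The Müger centre of $\mathcal E$ is $\langle z\rangle\simeq\mathrm{Rep}(\mathbb Z/2)$. Let $R=1\oplus z$ be its regular algebra, and choose an algebra isomorphism $\varphi:TR\to R$. The algebra isomorphisms $\varphi\circ T\varphi$ and $\gamma_R$ agree up to a sign on $z$. Replacing $k$ by $k+1$ changes the sign of $\gamma_z$. So we can choose $k$ to make them equal.

Then $R$ is a $\mathbb Z/2$-equivariant commutative algebra, and the reflection descends to the category $\mathcal E_R$ of $R$-modules. This category is modular, has positive dimensions, and is Witt equivalent to $\mathcal B\boxtimes\mathcal Q$, hence to $\mathcal B$.

By Theorem B, its anomaly is a pair of signs. Choose the rank-four category $\mathcal P$ from Section 6 with the same signs. Then
$$\mathcal C_\ell=\mathcal E_R\boxtimes\mathcal P$$
is anomaly-free. By Theorem A it is the circle category of an unoriented theory.

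The Witt group of metric groups embeds in the Witt group of nondegenerate braided fusion categories, and it is the direct sum over primes $r$ of the Witt groups of metric $r$-groups [DMNO, §5.3]. The class of $\mathcal C_\ell$ is the class of a form on $\mathbb Z/\ell$ plus the class of a form on a 2-group. The first summand is nonzero because $\ell$ is not a square.

Therefore $\mathcal C_\ell$ is not a Drinfeld centre. Its class has order two because it has a reflection. Projecting to the $\ell$-components shows that the classes for different $\ell$ are independent. ∎
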